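# Large genus asymptotics for the volumes of all strata of quadratic differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Aggarwal, Delecroix, Goujard, Zograf and Zorich on the large genus asymptotics of Masur–Veech volumes of strata of quadratic differentials. The estimate is uniform in the orders of the zeros and allows $o(g^{2/3})$ poles. It rests on two exact results: the completed volumes of odd strata form an explicit KdV tau function, and zeros of even order can be removed by a recursion.

## 1. Introduction

Nguyen [N] proved that integrals of energy functions such as $e^{-\mathrm{Area}}$ over moduli spaces of flat surfaces are finite, recovering the finiteness of Masur–Veech volumes. Applications require the size of these integrals. For Abelian differentials, Aggarwal [A1] and Chen–Möller–Sauvaget–Zagier [CMSZ] proved the uniform estimate
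$$\operatorname{Vol}\mathcal H(m_1,\dots,m_n)=\frac{4+O(1/g)}{\prod(m_i+1)}.\tag{1.1}$$

Let $\mathcal Q(d_1,\dots,d_n)$, with $d_i\ge-1$ and $\sum d_i=4g-4$, be a stratum of quadratic differentials that are not squares. Singularities are labelled, and $p$ denotes the number of poles. The analogue of (1.1) was conjectured in [ADGZZ] for $p\le\log g$. Aggarwal [A2] proved it for principal strata (all $d_i=\pm1$) with few poles. Exact expressions are known for strata with only odd orders [CMS, DGY, MP, S2], but the conjecture is listed as open in [MP] and [RZ]. We prove it.

**Theorem A.** *There is an absolute constant $K$ such that, for every stratum with $g\geq1$ and $p\le g^{2/3}$,*
$$\operatorname{Vol}\mathcal Q(d_1,\dots,d_n)=\frac4\pi\prod_{i=1}^n\frac{2^{d_i+2}}{d_i+2}\,(1+\varepsilon),\qquad|\varepsilon|\le K\Big(\frac1g+\frac{p^3}{g^2}\Big).$$

**Notation.** Put $\kappa_i=d_i+2$, so that the cone angles are $\pi\kappa_i$. The stratum has complex dimension $r=2g-2+n=\frac12\sum\kappa_i$. Let $A$ be the area. Let $\mu$ be Lebesgue measure in period coordinates, normalized so that the lattice of surfaces whose saddle connections all have holonomy in $\mathbb Z+i\mathbb Z$ has covolume one. With orbifold integrals, set
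$$Z(\kappa)=\int e^{-A}d\mu,\qquad \operatorname{Vol}=\frac{2^{r+1}Z(\kappa)}{(r-1)!},\qquad c(\kappa)=\frac{\pi\,Z(\kappa)\prod\kappa_i}{2^{r+1}(r-1)!}.$$
This is the normalization of [ADGZZ], and $c(\kappa)$ is the factor $1+\varepsilon$ in Theorem A. We put $Z=0$ if the stratum is empty, in particular if $g<0$.

Marking a regular point multiplies $Z$ by $r$ and does not change $c$. We therefore assume that no $\kappa_i$ equals $2$. Outside Section 4, the letter $K$ and the $O$-constants are absolute unless a dependence is indicated.

When all $\kappa_i$ are odd, Duryev–Goujard–Yakovlev [DGY] defined a *completed volume* $\overline{\operatorname{Vol}}$, which differs from $\operatorname{Vol}$ by boundary terms. Let $E_j$ be the Euler numbers, and put
$$\gamma_j=\frac{|E_j|\pi^j}{2j},\qquad R(w)=\exp\Big(-\sum_{j=2,4,\dots}\gamma_jw^{-j}\Big).$$

**Theorem B.** *Let $\tau$ be the KdV tau function of the point $\mathbb C[z^2]\oplus zR(z^2)\,\mathbb C[z^2]$ of the Sato Grassmannian. For odd $\kappa_1,\dots,\kappa_n$ put $F_\kappa=\partial_{t_{\kappa_1}}\cdots\partial_{t_{\kappa_n}}\log\tau|_{t=0}$. Then*
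$$\overline{\operatorname{Vol}}\,\mathcal Q(d_1,\dots,d_n)=\frac{2^{2g+1}F_\kappa}{(r-1)!\prod\kappa_i}.$$
*Moreover $F_\kappa=0$ unless $g$ is a nonnegative integer.*

**Theorem C.** *Let $\kappa=(2N,\kappa')$ with $N\ge2$. Let $\kappa^{[j]}$ be obtained from $\kappa'$ by replacing $\kappa_j$ with $\kappa_j+2N-2$. Then*
$$\begin{aligned}NZ(\kappa)={}&\frac12\sum_{j\ge2}(\kappa_j+2N-2)Z(\kappa^{[j]})\\&+\sum_{\substack{b+b'=2N-2\\ b,b'>0\text{ odd}}}bb'\Big(Z(b,b',\kappa')+\frac14\sum_{I\sqcup J=\{2,\dots,n\}}Z(b,\kappa_I)Z(b',\kappa_J)\Big)\\&+\sum_\Gamma\omega_\Gamma\Big(\prod_fb_f\Big)Z(\mathcal Q_\Gamma).\end{aligned}$$
*The last sum runs over the patterns with at least two edges defined in §4.4, and $0\le\omega_\Gamma\le2$.*

Sauvaget [S2] found a relation of the same shape for Veech's volumes, which correspond to the large $k$ limit of $k$-differentials. We prove Theorem C by integrating $e^{-A}$ by parts.

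Sections 2 and 3 treat odd strata. They use three main results from [MP], [CH] and [DKPS], which are stated where needed. Sections 4 and 5 treat even zeros.

## 2. Proof of Theorem B

### 2.1. Quoted results

Let $\zeta=c_1(\mathcal O(1))$ be the tautological class. Let $I(\kappa)$ be the integral of $\zeta^{r-1}$ against the twisted double ramification cycle. Möller and Prado [MP, Theorem 1.1] prove
$$\overline{\operatorname{Vol}}=\frac{2^{2g+1}(i\pi)^r}{(r-1)!}\,I(\kappa).\tag{2.1}$$

Let $\Omega(\rho;a)\in H^*(\overline{\mathcal M}_{g,n})$ be the push-forward of $c(-R\pi_*L)$ from the space of roots $L^{\otimes\rho}\cong\omega_{\log}^{\otimes2}(-\sum a_ix_i)$. For large $\rho$, the number $\rho^{2r-1}\int\Omega(\rho;\kappa)$ is a polynomial in $\rho$. The Hodge–DR theorem of Chiodo and Holmes [CH] gives
$$I(\kappa)=[\rho^{r-1}]\ \rho^{2r-1}\textstyle\int\Omega(\rho;\kappa).\tag{2.2}$$

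We use the infinite wedge [OP] of the space with basis $e_k$, $k\in\mathbb Z+\frac12$. Put $\Lambda e_k=e_{k-1}$ and $\mathsf Ke_k=ke_k$, so that $\Lambda^m$ acts on the wedge as $\alpha_m$. Since $n\ge2$, additive scalars in operators do not affect the connected correlators $\langle\cdot\rangle^\circ$, and we ignore them. For an integer $s\ge1$, define
$$U=e^{\Lambda^2/2\hbar}\,e^{\hbar^s\mathsf K^{s+1}/(s+1)},\qquad h_{g,\mu}\prod\mu_i=[\hbar^r]\Big\langle\prod_iU\Lambda^{-\mu_i}U^{-1}\Big\rangle^\circ.$$
Write $\mu_i=2s[\mu_i]+\langle\mu_i\rangle$ with $0\le\langle\mu_i\rangle<2s$. Zvonkine's formula, proved in [DKPS], states that
$$h_{g,\mu}=s^r(2s)^{\frac{2r+|\mu|}{2s}}\prod_i\frac{(\mu_i/2s)^{[\mu_i]}}{[\mu_i]!}\int\frac{\Omega(2s;\,2s-\langle\mu\rangle)}{\prod(1-\mu_i\psi_i/2s)}.\tag{2.3}$$

Put $x=\log z-z^{2s}$ and $J=1-2sz^{2s}$, so that $\partial_x=J^{-1}z\partial_z$. A change of variable in a residue gives, for any Laurent series $f$,
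$$\sum_{\mu\in\mathbb Z}e^{\mu x}\,[z^\mu]\big(e^{\mu z^{2s}}f\big)=f/J.\tag{2.4}$$
We compute $H=\sum_\mu h_{g,\mu}\prod e^{\mu_ix_i}$ in two ways as a rational function of $z_1,\dots,z_n$, and expand it at infinity. Take $2s>\max\kappa_i$.

### 2.2. The intersection numbers

By (2.3) and (2.4),
$$H=s^r\sum_{1\le a_i\le2s}(2s)^{n+\frac{2r-|a|}{2s}}\int\Omega(2s;a)\prod_i\sum_{k\ge0}\Big(\frac{\psi_i\partial_{x_i}}{2s}\Big)^k\Big(\frac{z_i^{2s-a_i}}{J_i}-\delta_{a_i,2s}\Big).$$
At infinity, $z^{2s-a}/J=-z^{-a}(1+O(z^{-2s}))/2s$, and $\partial_x$ lowers degrees by $2s$. So the coefficient of $\prod z_i^{-\kappa_i}$ in $H$ is $(-1)^ns^r\int\Omega(2s;\kappa)$.

Let CT denote the average over a torus $|z_1|>\dots>|z_n|>1$. Then
$$s^r\prod\kappa_i\int\Omega(2s;\kappa)=\operatorname{CT}\Big(\prod_iz_i^{\kappa_i}J_i\Big)\partial_{x_1}\cdots\partial_{x_n}H.\tag{2.5}$$

### 2.3. The operators

We first obtain a closed formula for $H$ by the method of [BDKS]. Put $y=z^2$ and
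$$\mathcal E(z,u)=\sum_mz^{-m}\Lambda^me^{\hbar u(\mathsf K-m/2)},\qquad\widetilde{\mathcal E}(z,u)=e^{y(\sinh(\hbar u)/\hbar-u)}\mathcal E(z,u),$$
$$G_v(y)=\exp\frac{(y+v\hbar/2)^{s+1}-(y-v\hbar/2)^{s+1}}{(s+1)\hbar}.$$
Since $[\Lambda^2,\mathcal E]=2y\sinh(\hbar u)\,\mathcal E$, conjugating by the two factors of $U$ gives
$$U\Lambda^{-\mu}U^{-1}=[z^\mu]\,G_\mu(y+\partial_u)\,\widetilde{\mathcal E}(z,u)\big|_{u=0}.$$

Let $w=\langle\prod_i\widetilde{\mathcal E}(z_i,u_i)\rangle^\circ$. By Wick's formula, each $\hbar$-coefficient of $w$ is polynomial in the $u_i$ and rational in the $z_i$, with poles only on the diagonals. The series $w$ is homogeneous of degree $0$ if $y_i$, $\hbar$ and $u_i^{-1}$ have degree $1$. The commutation relations of the modes of $\mathcal E$ [OP] show that $w=O(\hbar^{n-2})$.

Write $e^{-vy^s}G_v(y+\eta)=\sum_jv^jP_j(y,\eta)$, a power series in $\eta$ and $\hbar$ with coefficients polynomial in $v$ and $y$. The correlator defining $h_{g,\mu}$ vanishes at order $\hbar^r$, $r>0$, if some $\mu_i\le0$. So (2.4) gives the identity of rational functions
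$$\partial_{x_1}\cdots\partial_{x_n}H=[\hbar^r]\prod_i\Big(\sum_j\partial_{x_i}^j\,J_i^{-1}P_j(y_i,\partial_{u_i})\Big)w\Big|_{u=0}.$$

Insert this in (2.5) and integrate by parts. The $i$-th factor becomes $\sum_jP_j(y_i,\partial_{u_i})\,(-\partial_{x_i})^jz_i^{\kappa_i}$.

Put $Y=y^s$. Up to terms of lower degree, $-\partial_x=\partial_Y$. If $v$ has degree $-s$ and $\eta$ has degree $1$, the top degree part of $\sum v^jP_j$ is $\exp(v((y+\eta)^s-y^s))$. Taylor's formula in $Y$ therefore gives
$$\sum_jP_j(y,\eta)(-\partial_x)^jz^{a}=(y+\eta)^{a/2}+\text{terms of lower degree}.$$
Since $\sum\kappa_i/2=r$, the lower terms contribute functions of negative total degree in the $z_i$ at order $\hbar^r$. These have zero constant term. Hence
$$s^r\prod\kappa_i\int\Omega(2s;\kappa)=[\hbar^r]\Big\langle\prod_iO_{\kappa_i}\Big\rangle^\circ,\qquad O_a=[z^0]\,(y+\partial_u)^{a/2}\widetilde{\mathcal E}(z,u)\big|_{u=0}.\tag{2.6}$$
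The right side does not depend on $s$. By (2.2), it equals $2^{-r}I(\kappa)\prod\kappa_i$. It is defined for any odd $\kappa_i$, and vanishes if $r<n-2$.

### 2.4. Identification of the tau function

The operator $O_a$ has the form $\sum_l\hbar^l\Lambda^{a-2l}q_l(a,\mathsf K)$ with polynomials $q_l$. For even $a\ge0$ it equals
$$e^{\Lambda^2/2\hbar}(\hbar\mathsf K)^{a/2}e^{-\Lambda^2/2\hbar}=(\Lambda^2+\hbar\mathsf K)^{a/2}.$$

Set $\hbar=1$ and identify $e_k$ with $z^{-k-1/2}$. Then $\Lambda=z$, and the vacuum is $\mathbb C[z]$. Define an operator $T$ by the Stirling expansions
$$Tz^j=\phi_j=2^{j/2}\,\frac{\Gamma(z^2/2+j/2+1/4)}{\Gamma(z^2/2+1/4)}=z^j(1+O(z^{-2})).$$
Their coefficients are polynomial in $j$.

The relation $\phi_{j+2}=(z^2+j+\frac12)\phi_j$ says that $\Lambda^2+\mathsf K=T^{-1}\Lambda^2T$. So $O_a=T^{-1}\Lambda^aT$ for even $a\ge 0$, and then for all $a$ by polynomiality.

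Since $T$ is unipotent and raises energy, it fixes the covacuum. The correlator in (2.6) is therefore $\partial_{t_{\kappa_1}}\cdots\partial_{t_{\kappa_n}}\log\tau_0(0)$, where $\tau_0$ is the tau function of $T\mathbb C[z]=\mathbb C[z^2]\oplus\phi_1\mathbb C[z^2]$. Stirling's series gives
$$\phi_1=z\exp\Big(-\sum_{j=2,4,\dots}\frac{E_j}{2j\,(2z^2)^j}\Big).$$

Replacing $z^2$ by $z^2/2\pi i$ turns $\tau_0$ into $\tau$ and multiplies the correlator by $(2\pi i)^r$. Thus $F_\kappa=(i\pi)^rI(\kappa)\prod\kappa_i$, and (2.1) gives the formula. Finally, $F_\kappa=0$ unless $r$ is even and $r\ge n-2$, that is, unless $g\in\mathbb Z_{\ge0}$. ∎

For example, $F_{1,1,1,1}=\pi^2$, $F_{5,1,1,1}=5\pi^4/2$ and $F_{7,5}=365\pi^6/64$. These give $\operatorname{Vol}\mathcal Q(-1^4)=2\pi^2$, the value $\overline{\operatorname{Vol}}\,\mathcal Q(3,-1^3)=2\pi^4/3$ of [DGY], and the value $I(7,5)=-73/448$ of [MP].

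## 3. Odd strata

**Proposition 3.1.** *If all $\kappa_i$ are odd, then $c(\kappa)\le K$ and $c(\kappa)=1+O(1/r+p^3/r^2)$.*

Define $\bar c$ from $\overline{\operatorname{Vol}}$ as $c$ is defined from $\operatorname{Vol}$. By Theorem B and the asymptotics of the Euler numbers,
$$\bar c(\kappa)=\frac{\pi F_\kappa}{2^{n+r-1}(r-1)!},\qquad\gamma_r=\frac2\pi\,2^r(r-1)!\,(1+O(3^{-r})).\tag{3.1}$$
There are finitely many $\kappa$ for each $r$, so we may assume $r$ large in all estimates.

### 3.1. Elementary estimates

Consider a tuple with sum at most $2r$, having $p$ entries equal to $1$ and all other entries at least $3$.

**(E1)** *For each $\delta>0$ there is $\sigma>0$ such that, if $p\le\sigma r$ and $\delta r\le D\le r/2$, at most $K_\delta e^{-\sigma r}\binom rD$ subtuples have sum at most $2D$.*

Indeed, their number is at most $2^p\exp(\frac23r\mathsf H(D/r))$, where $\mathsf H$ is the binary entropy, while $\binom rD\ge e^{r\mathsf H(D/r)}/(r+1)$.

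**(E2)** *At most $p^ir^j/(i!\,j!)$ subtuples consist of $i$ ones and $j$ other entries, and*
$$\frac{p^ir^j}{i!\,j!}\cdot\frac{D!}{r^D}\le e^{2D}(p/r)^i(D/r)^{D-i-j}.$$

**(E3)** *For each $L$ there are $K_L$ and $\delta_L>0$ such that, for $\delta\le\delta_L$, $p\le\delta r$ and $\nu\in\{2,3\}$,*
$$\sum_{2\le D\le\delta r}L^D\Big(\frac{p+D}r\Big)^{\max(\nu,D/3)}\le K_L\Big(\frac{p+1}r\Big)^\nu.$$

To see this, factor out $((p+D)/r)^\nu$ and compare the rest with a geometric series.

### 3.2. At most four poles

**Lemma 3.2.** *If $p\le4$, then $\bar c(\kappa)=1+O(1/r)$.*

*Proof.* Write $R=\sum R_Jw^{-J}$ and $1/R=\sum R'_Jw^{-J}$, where only even $J$ occur. Since $\sum_{2\le a\le J-2}\gamma_a\gamma_{J-a}=O(\gamma_J/J^2)$, both $-R_J$ and $R'_J$ equal $\gamma_J(1+O(J^{-2}))$.

The subspace in Theorem B has a basis of the form $z^j+(-1)^j\sum_{i\ge0}d_{ij}z^{-i-1}$, $j\ge0$. Here $d_{ij}=0$ unless $j=2l+1$ and $i+j+1=2J$ with $J$ even. In that case
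$$d_{ij}=-\sum_{a\le l}R'_aR_{J-a}=\gamma_J(1+O(J^{-2})).$$

The Schur expansion of $\tau$, Giambelli's formula and the Cauchy–Binet formula give $\tau=\det(1+d\,\mathsf s^{\mathsf T})$, where $\mathsf s_{ij}=s_{(i|j)}(t)$ is a hook Schur function. Taking the logarithm,
$$F_\kappa=\sum_{s\ge1}\frac{(-1)^{s-1}}s\sum_{I_1\sqcup\dots\sqcup I_s=\{1,\dots,n\}}\ \sum_{i_l,j_l}\ \prod_{l\in\mathbb Z/s}d_{i_lj_l}\,\chi^{(i_{l+1}|j_l)}(\kappa_{I_l}).$$
As all parts are odd, the hook characters satisfy
$$\sum_j\chi^{(i|j)}(\kappa_I)\,x^j=\frac{\prod_{m\in I}(1+x^{\kappa_m})}{1+x}.\tag{3.2}$$
For $I=\{1,\dots,n\}$, the characters with odd $j$ sum to $2^{n-2}$, and each has absolute value at most $2^n$. So the term $s=1$ equals $2^{n-2}\gamma_r(1+O(1/r))$.

For $s\ge2$ we use the following inequality, valid for $x,y>0$:
$$|\chi^{(i|j)}(\kappa_I)|\,x^iy^j\max(x,y)\le\prod_{m\in I}(x^{\kappa_m}+y^{\kappa_m}).\tag{3.3}$$
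By symmetry assume $y\le x$. By (3.2), $|\chi^{(i|j)}|$ is at most the number of subtuples with sum at most $j$. Each of them contributes at least $x^{i+1}y^j$ to the right side. This proves (3.3).

Fix the numbers $J_l=(i_l+j_l+1)/2\ge2$, whose sum is $r$, and put $x_l=(J_l/r)^{1/3}$. For each $(I_l)$ there are at most $2J_{\min}$ choices of indices, since any one index determines all the others. Also
$$\prod_l\max(x_l,x_{l+1})\ge\frac{x_{\max}}{x_{\min}}\prod_lx_l,\qquad\prod_{m=1}^n\Big(2\sum_lx_l^{\kappa_m}\Big)\le2^ns^4.$$
Stirling's formula gives $\prod\gamma_{J_l}\le K^s\gamma_r\prod(J_l/r)^{J_l}$.

Apply (3.3) with $(x,y)=(x_{l+1},x_l)$ and sum over $(I_l)$. The contribution of $(J_l)$ is at most
$$2^n\gamma_r\,K^sJ_{\min}(J_{\min}/J_{\max})^{1/3}\prod_l(J_l/r)^{J_l/3}.$$
We have $J_{\max}\ge r/s$, and all the other $J_l$ are at most $r/2$. So the terms with $s\ge2$ total at most
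$$2^n\gamma_r\,r^{-1/3}\sum_{s\ge2}K^s\Big(\sum_{2\le J\le r/2}J^{4/3}(J/r)^{J/3}\Big)^{s-1}.$$
The inner sum is $O(r^{-2/3})$, so this is $O(2^n\gamma_r/r)$. Now use (3.1). ∎

### 3.3. Completed and true volumes

**Lemma 3.3.** *We have $\bar c\ge c$. If $c$ is bounded on odd strata, then $\bar c-c=O(1/r)$.*

*Proof.* For a stratum, let $v$ denote the integral of the top power of $\zeta$ over its compactification. The graph formula of [MP], which for $n\ge4$ recovers that of [DGY], is
$$I(\kappa)=v(\kappa)+\sum_{\text{graphs}}\frac{\prod_{\text{edges}}\text{twist}}{2^h|\mathrm{Aut}|}\prod_{\text{vertices}}v.$$
Each graph has $h\ge1$ unmarked top vertices, which we call petals. A petal is the square of a minimal stratum $\mathcal H(2g'-2)$, attached by an edge of twist $4g'-2$. By [S1], it has
$$v=(-1)^{g'}\frac{(2g'-1)!\,\operatorname{Vol}\mathcal H(2g'-2)}{4\pi^{2g'}}.$$
There are two kinds of graphs.

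* *Sunflowers* have one further top vertex, an odd stratum $\kappa^*$ with $n$ singularities. Each bottom vertex has genus zero. It carries one marking $i$, one edge of twist $\kappa_i^*$ to that top vertex, and $h_i\ge1$ petals.
* *Special stars* occur only for $n=2$. A single bottom vertex of genus zero carries both markings and all petals.

Consider a bottom vertex with $h'$ petals. Let $a_j$ be the orders plus two at its $h'+2$ special points, and let $S$ be the sum of the positive $a_j$. We claim that
$$0\le v\le(2S(h'+2))^{h'-1}.\tag{3.4}$$

The leading coefficient of the differential at the $j$-th point shows that $\zeta+a_j\psi_j$ is an effective divisor $B_j$, supported where that point is not on the top level. At most two $a_j$ are positive, so by stability the top level always contains a point with $a_j<0$. Thus every curve lies outside some $B_j$ with $a_j<0$. Since the $\psi_j$ are nef, $\zeta$ is nef.

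All twists and all $|a_j|$ are at most $S$. Hence $B_j\le S\Delta$, where $\Delta$ is the boundary of $\overline{\mathcal M}_{0,h'+2}$. Since $\sum\psi_j-\Delta$ is effective, so is $2S\sum\psi_j-\zeta$. Comparing top powers of nef classes gives (3.4).

All terms in the graph formula therefore have the sign $(-1)^{r/2}$, and $\bar c\ge c$.

A sunflower whose petals have total genus $G$ contributes to $\bar c$ the amount
$$\frac{c(\kappa^*)}{|\mathrm{Aut}|}\,\frac{(r-2G-1)!}{4^G(r-1)!}\prod_{\text{bottom}}\kappa_iv\prod_{\text{petals}}\pi^{2g'}(2g'-1)|v|.$$
By (1.1), a petal factor is at most $K(2g'-1)!$. By (3.4), $\kappa_iv/h_i!\le(K\kappa_i)^{h_i}$. Induction on $h$ gives
$$\sum_{g_1+\dots+g_h=G}\prod_l(2g_l-1)!\le K^h(2G-2h+1)!.$$
So if $c$ is bounded, the sunflowers contribute at most
$$\sum_{h\le G<r/2}4^{-G}(Kr)^h\frac{(2G-2h+1)!\,(r-2G-1)!}{(r-1)!}\le\sum_{h,G\ge1}4^{-G}(K'/r)^h=O(1/r).$$
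The same bounds with $G=r/2$ show that the special stars contribute $O(r^32^{-r})$. ∎

### 3.4. Proof of Proposition 3.1

The function $u=\partial_{t_1}^2\log\tau$ satisfies the KdV equation $4u_{t_3}=u_{t_1t_1t_1}+12uu_{t_1}$ [SW]. By (3.1), this reads
$$\bar c(3,1,1,\kappa')=\bar c(1^5,\kappa')+\frac6\pi\sum_{I\sqcup J}\frac{(r_1-1)!(r_2-1)!}{(r-1)!}\,\bar c(1^2,\kappa'_I)\,\bar c(1^3,\kappa'_J),\tag{3.5}$$
where $r_1+r_2=r$ are the dimensions of the two factors. All terms are nonnegative. So when $p\ge5$, replacing three poles by a simple zero does not decrease $\bar c$. Lemma 3.2 now shows that $\bar c$, and hence $c$, is bounded.

Let $D=\min(r_1,r_2)$. Suppose the corresponding part of $\kappa'$ has $i$ poles and $j$ other entries. In a nonzero term, $D\ge2$, $i+j\le D$ and $3j\le2D-2$. By (E2), the terms with given $D$ total at most $K^D((p+D)/r)^{\max(2,D/3)}$.

By (E1) and (E3), the sum in (3.5) is therefore $O(p^2/r^2)$ when $p\le\sigma r$, for some absolute $\sigma>0$. Applying (3.5) at most $p/3$ times gives $\bar c=1+O(1/r+p^3/r^2)$. For $p>\sigma r$ this follows from boundedness. Lemma 3.3 completes the proof. ∎

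## 4. Proof of Theorem C

In this section $\kappa=(2N,\kappa')$ is fixed, and constants may depend on it. Let $z_1$ be the zero of angle $2\pi N$, and let $\Sigma$ be the singular set of a surface $S$. We work on the finite cover of the stratum on which a horizontal ray at $z_1$ is chosen, and divide integrals by its degree. This cover is a manifold.

### 4.1. Setting

Let $\mathcal L$ be the local system of parallel horizontal vector fields on $S\setminus\Sigma$. It is nontrivial, and the chosen ray trivializes it near $z_1$. Put $T=H^1_c(S\setminus\Sigma;\mathcal L)$ and $\langle v,v'\rangle=\int v\wedge v'$.

The period coordinates are $(x,y)\in T\oplus T$, and $A=\langle x,y\rangle$. For $v\in T$ write $v^x=(v,0)$ and $v^y=(0,v)$. A saddle connection $\gamma$, with an orientation and a trivialization of $\mathcal L$ along it, defines a linear form $v\mapsto v(\gamma)$.

Let $e\in T$ be the class of $dg_1$, where $g_1$ is a bump function equal to $1$ near $z_1$. The constant vector fields $e^x$ and $e^y$ move $z_1$ relative to the rest of the surface. They preserve $A$, because $\langle e,\cdot\rangle=0$. Note that $e(\gamma)\in\{0,\pm1,\pm2\}$.

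Let $\ell$ be the length of the shortest saddle connection. Let $\ell_2$ be the least $L$ such that two saddle connections of length at most $L$ define independent linear forms. The estimates of Masur–Smillie [MS], in the form given by Dozier [D], say that in area one these loci have measure $O(\epsilon^2)$ for $\ell\le\epsilon$, and $O(\epsilon^2\lambda^2)$ for $\ell\le\epsilon$, $\ell_2\le\lambda$. Since $r\geq3$, integrating over the area gives
$$\int_{\ell\le\epsilon}(1+A)e^{-A}d\mu=O(\epsilon^2),\qquad\int_{\ell\le\epsilon,\ \ell_2\le\lambda}(1+A)e^{-A}d\mu=O(\epsilon^2\lambda^2).\tag{4.1}$$

For a class in $T$ or $T\oplus T$, let $\|\cdot\|_S$ be the infimum of the sup norms of its smooth compactly supported representatives. This is a variant of the norm of [AGY]. Clearly
$$|v(\gamma)|\le\|v\|\,|\gamma|,\qquad|\langle x,v\rangle|\le A\|v\|,\qquad\|e\|\le K/\ell.$$
If $\|\Delta\|\le1/10$, adding a small representative of $\Delta$ to $(dx,dy)$ defines a surface $S+\Delta$. The identity map is $(1+K\|\Delta\|)$-bi-Lipschitz and is an isometry near $\Sigma$. Hence $\log\ell$, $\log\ell_2$, $\log A$ and $\log\|v\|_S$ are Lipschitz for this norm.

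### 4.2. A vector field with constant weighted divergence

Let $\varphi$ be the polar angle at $z_1$. Consider closed $\mathcal L$-valued 1-forms on $S\setminus\Sigma$ that equal $d\varphi/2\pi N$ near $z_1$ and vanish near the other singularities. Let $\Theta_S$ be the set of such forms modulo differentials of compactly supported functions. It is an affine space over $T$, nonempty by the construction below.

Keeping a form fixed while passing from $S$ to $S+\Delta$ defines a flat connection $\nabla$ on $\Theta$. For a section $\theta$, put $P=\int dx\wedge\theta$ and $f_\gamma=\int_\gamma\theta$. Then
$$e^xP=\langle x,\nabla_{e^x}\theta\rangle-1,\qquad(\nabla\theta)(\gamma)=df_\gamma-\frac{e(\gamma)}{2\pi N}\,d\arg\gamma.\tag{4.2}$$
The first identity holds because $\int dg_1\wedge d\varphi=-2\pi N$. The second holds because the ends of $\gamma$ at $z_1$ turn by $d\arg\gamma$.

**Lemma 4.1.** *There is a locally Lipschitz section $\theta$ such that $\|\nabla_\Delta\theta\|\le K\|\Delta\|/\ell$, $|P|\le KA/\ell$, and $|f_\gamma|\le K$ for every shortest saddle connection $\gamma$.*

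*Proof.* We first construct on each $S$ a form $\theta_0(S)$ that equals $d\varphi/2\pi N$ within distance $\ell/20$ of $z_1$ and has norm at most $K/\ell$ elsewhere.

The orientation double cover is connected. Around the two preimages of $z_1$, take the forms $\pm d\varphi/2\pi N$, cut off between radii $\ell/8$ and $\ell/4$. The differential of their sum has size $O(\ell^{-2})$ and total mass zero, and is supported in two annuli.

The complement of the $\ell/10$-neighbourhood of the singularities is connected. Cover it by embedded discs of radius $\ell/100$ with bounded overlap. Transporting the mass from one annulus to the other along a chain of distinct discs gives a primitive of size $O(1/\ell)$ supported in these discs. Subtract this primitive and take the anti-invariant part to obtain $\theta_0(S)$. We make these choices measurably in $S$.

For $\|\Delta\|\le1/10$, parallel transport satisfies
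$$\|\theta_0(S+\Delta)-\theta_0(S)\|\le K/\ell.$$
Indeed, on a disc about $z_1$ of radius comparable to $\ell$, the difference is $d(\varphi'-\varphi)/2\pi N$, where $\varphi'$ is the new polar angle. The function $\varphi'-\varphi$ is bounded and vanishes near $z_1$. Subtracting the differential of a cut-off of $(\varphi'-\varphi)/2\pi N$ leaves a form of size $O(1/\ell)$.

Now fix a smooth bump function $\varrho\geq0$ supported in $[-1/10,1/10]$ with $\varrho(0)>0$, and set
$$\theta(S)=\frac{\int\varrho(\|\Delta\|_S)\,\theta_0(S+\Delta)\,d\Delta}{\int\varrho(\|\Delta\|_S)\,d\Delta}.$$
In a period chart the kernel is $\varrho(\|S'-S\|_S)$, which is uniformly Lipschitz in $S$. This gives the bound on $\nabla\theta$. The other two bounds hold for $\theta_0$, and pass to $\theta$ since $\|\theta-\theta_0\|\le K/\ell$. ∎

Let $\operatorname{div}\theta$ be the trace of the endomorphism $v\mapsto\nabla_{v^y}\theta$ of $T$. Define
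$$V=\nabla_{e^x}\theta,\qquad U=V^y+(P-\operatorname{div}\theta)\,e^x.$$
Mixed derivatives commute, so $\operatorname{div}V^y=e^x(\operatorname{div}\theta)$ in the sense of distributions. Also $UA=\langle x,V\rangle$. With (4.2) and Lemma 4.1, this gives
$$\operatorname{div}(e^{-A}U)=-e^{-A},\qquad\|U\|\le K(1+A)/\ell^2.\tag{4.3}$$

### 4.3. The flux through the boundary

Fix a smooth nondecreasing function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $0<4\epsilon<\lambda<1/2$, put $\chi_\epsilon=\chi(\ell/\epsilon)$ and $\eta=\chi(\ell_2/\lambda)$. Write $d\nu=e^{-A}d\mu$.

The sets $\{\ell\ge\epsilon,\ A\le A_0\}$ are compact, and $e^{-A}$ removes all boundary terms at large area. So (4.3) and (4.1) give
$$Z(\kappa)+O(\epsilon^2)=\int U\chi_\epsilon\,d\nu=\int\eta\,U\chi_\epsilon\,d\nu+O(\lambda^2).\tag{4.4}$$

On the open set $\{\ell<\lambda<\ell_2\}$, the shortest saddle connections define a single linear form $\gamma$, up to sign. Let $s+it$ be its holonomy and put $k=e(\gamma)$, which is locally constant. Let $f$ be the average of $f_\gamma$ over these saddle connections. Put $\beta=(\nabla\theta)(\gamma)$, a closed 1-form by (4.2). The integrands below do not depend on the sign of $\gamma$.

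*Where $k=0$.* Here $U\chi_\epsilon=(e^xf)\,\partial_t\chi_\epsilon$, and $\partial_t\chi_\epsilon$ is constant along $e^x$. Integration by parts gives $-\int f\,\partial_t\chi_\epsilon\,(e^x\eta)\,d\nu$. The integrand is $O(\epsilon^{-2})$ and is supported in $\{\ell\le2\epsilon,\ \ell_2\le2\lambda\}$. So the contribution is $O(\lambda^2)$.

*Where $k\ne0$.* Write $U=U_1+U_2$, with
$$U_1=\big(\beta(e^x)e^y-\beta(e^y)e^x\big)/k.$$
Since $\beta$ is closed, $\operatorname{div}(e^{-A}U_1)=0$. So $U_2$ also satisfies (4.3), and moreover $U_2t=0$.

Put $\omega=\chi(|t|/\lambda\epsilon)$. By rotation invariance and (4.1), $\int\eta(1-\omega)\,U_2\chi_\epsilon\,d\nu=O(\lambda)$. Since $U_2\omega=0$, integration by parts gives
$$\int\eta\omega\,U_2\chi_\epsilon\,d\nu=\int(1-\chi_\epsilon)\,\omega\,(U_2\eta-\eta)\,d\nu=O\big(\lambda^2\log(1/\lambda)+\epsilon^2\big).$$
The last bound follows by applying (4.1) to dyadic ranges of $\ell$ in $[\lambda\epsilon,2\epsilon]$.

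Finally, by (4.2),
$$U_1\chi_\epsilon=\frac1k(df\wedge d\chi_\epsilon)(e^x,e^y)+\frac{k^2\chi'(\ell/\epsilon)}{2\pi N\epsilon\ell}.$$
After integration by parts, the first term contributes $-\int(f/k)(d\eta\wedge d\chi_\epsilon)(e^x,e^y)\,d\nu=O(\lambda^2)$. Thus (4.4) becomes
$$NZ(\kappa)=\int\eta\,\frac{k^2\chi'(\ell/\epsilon)}{2\pi\epsilon\ell}\,d\nu+O(\lambda).\tag{4.5}$$

### 4.4. Collapsing

We evaluate (4.5) by a local surgery of the kind used in [EMZ, MZ]. Let $S$ lie in the support of the integrand, and let $G$ be the union of its saddle connections shorter than $\lambda$.

These define proportional linear forms, and $k\ne0$. So there is a complex number $w$ such that every edge $\gamma'$ of $G$ has holonomy $-e(\gamma')w$. Each edge is therefore a segment of length $|w|$ from $z_1$ to another singularity, or a loop at $z_1$ of length $2|w|$. All ends at $z_1$ leave in one of the $N$ directions determined by $w$.

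Cut $S$ along the $N$ segments of length $|w|$ in these directions. They cover $G$ and split $z_1$ into $N$ sectors of angle $2\pi$. Glue the two sides of each sector together. In period coordinates this is translation by $we$.

The result $S'$ has the same area as $S$, and one component for each component of $S\setminus G$. Each face $f$ of the ribbon graph $G$ becomes a marked point of angle $\pi b_f$, where
$$b_f=\sum_{\text{corners of }f}(\text{angle}/\pi-1)>0.$$

Call a component *Abelian* if $\mathcal L$ is trivial on it, and *quadratic* otherwise. The *pattern* $\Gamma$ of $S$ records the ribbon graph $G$ with its vertex labels and corner angles, and the type, faces and singularities of each component. Let $\mathcal Q_\Gamma$ be the product of strata containing $S'$, with Abelian components regarded as squares. Let $Z(\mathcal Q_\Gamma)$ be the integral of $e^{-A}$ over it.

Let $E$ be the number of edges, and put $S^\circ=S\setminus\Sigma$. With integral coefficients in $\mathcal L$, there is an exact sequence
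$$0\to H^1_c(S^\circ\setminus G)\to H^1_c(S^\circ)\to\mathbb Z^E\to H^2_c(S^\circ\setminus G)\to\mathbb Z/2\to0.$$
In $H^2_c(S^\circ\setminus G)$, an Abelian component contributes $\mathbb Z$ and a quadratic component contributes $\mathbb Z/2$. The image of $H^1_c(S^\circ)$ in $\mathbb Z^E$ has rank one. This has three consequences.

1. There are exactly $E-1$ Abelian components, and $\dim\mathcal Q_\Gamma=r-1$.
2. We have $d\mu=\iota^{-2}\,ds\,dt\,d\mu_{\mathcal Q_\Gamma}$, where $\iota\mathbb Z$ is the set of values of $\gamma$ on the lattice.
3. If $E=1$, then $\iota=1$ when $S'$ is connected, and $\iota=2$ otherwise.

Conversely, fix $S'\in\mathcal Q_\Gamma$ and a small holonomy $\pm(s+it)$. To reverse the surgery, one chooses one of the $b_f$ rays in this direction at each face point. Choices related by $\operatorname{Aut}\Gamma$ give the same surface. Choices that produce the square of an Abelian differential are discarded, and there are none if $E=1$.

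For the remaining choices, $\ell_2$ stays bounded below as $s+it\to0$. Indeed, all corner angles are at least $\pi$, so the only short saddle connections are the edges of $G$, and these are proportional by the exact sequence.

The integral of $\chi'(\ell/\epsilon)/2\pi\epsilon\ell$ over $\mathbb C/\pm1$ is $1/2$. Let $\epsilon\to0$ and then $\lambda\to0$ in (4.5). By dominated convergence,
$$NZ(\kappa)=\sum_\Gamma\omega_\Gamma\Big(\prod_fb_f\Big)Z(\mathcal Q_\Gamma),\qquad0\le\omega_\Gamma\le\frac{k^2}{2\iota^2|\operatorname{Aut}\Gamma|},$$
with equality on the right if $E=1$.

An edge from $z_1$ to $z_j$ has $|k|=1$ and one face, with $b_f=\kappa_j+2N-2$. A loop has $|k|=2$ and two faces, with odd $b,b'$ summing to $2N-2$. Summing over ordered pairs of faces introduces a factor $1/2$. These patterns give the first two lines of Theorem C. ∎

As a check, take $\mathcal Q(4,-1^4)$. The four kinds of terms give
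$$3Z=\tfrac{25}{24}\pi^4+\tfrac98\pi^4+0+\tfrac1{12}\pi^4,$$
where the last term comes from $\mathcal Q(-1^4)\times\mathcal H(0)$. Hence $\operatorname{Vol}=2\pi^4$, in agreement with [RZ, Theorem 1.1].

## 5. Proof of Theorem A

In terms of $c$, Theorem C reads
$$c(\kappa)=\sum_{j\ge2}\frac{\kappa_j}{2(r-1)}\,c(\kappa^{[j]})+\frac1{r-1}\sum_{\substack{b+b'=2N-2\\ b,b'\text{ odd}}}c(b,b',\kappa')+\mathcal R(\kappa).\tag{5.1}$$
Here $\mathcal R\ge0$ collects the separating loops and the patterns with $E\ge2$. The displayed coefficients sum to exactly $1$. Following Aggarwal's treatment of the Witten–Kontsevich recursion [A2] (see also [GYZ]), we regard them as transition probabilities.

### 5.1. The remainder

For a pattern in $\mathcal R$, let $D$ be $r-1$ minus the dimension of its largest quadratic component, with $D=r-1$ if there is none. Always $D\ge2$.

Say that the pattern has *type I* if it has two quadratic components and the smaller contains a pole of $\kappa$. Otherwise it has *type II*.

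**Lemma 5.1.** *Each pattern has at most two quadratic components, and these have at most $p+2$ poles in total. In type I, the larger has at most $p$ poles. There are weights $w_\Gamma\ge0$ such that*
$$\mathcal R\le\sum_\Gamma w_\Gamma\prod_{v\text{ quadratic}}c(v)$$
*and the following hold.*

*(a) $\sum w_\Gamma\le K$.*

*(b) For each $L$, all sufficiently small $\delta$, and $p\le\delta r$,*
$$\sum_{D\le\delta r,\ \mathrm{I}}L^Dw_\Gamma\le K_L(p/r)^3,\qquad\sum_{D\le\delta r,\ \mathrm{II}}L^Dw_\Gamma\le K_L/r^2.$$

*(c) For each $\delta>0$ there is $\sigma>0$ such that $\sum_{D>\delta r}w_\Gamma\le K_\delta e^{-\sigma r}$ whenever $p\le\sigma r$.*

*Proof.* **Shapes.** Let $q$ be the number of quadratic components. The graph dual to $G$ is connected, with $E$ edges and $E-1+q$ vertices. The boundary holonomies of an Abelian component sum to zero, so it has valence at least $2$. Thus
$$\sum_{\text{Abelian}}(\mathrm{val}-2)+\sum_{\text{quadratic}}(\mathrm{val}-1)=2-q$$
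is a sum of nonnegative terms. Hence $q\le2$, all valences are at most $4$, and the quadratic components have at most two corners in total. This proves the statements about poles.

The dual graph is a subdivision of one of finitely many graphs, and $G$ is recovered from it by bounded local data. So there are at most $K^E$ shapes, and we order the components of each. Euler's formula shows that $G$ has at most $2-q$ vertices besides $z_1$.

**Weights.** Let $d_v$ be the dimension of a component $v$, and let $I_v$ be the set of singularities of $S$ inside it. If $v$ is Abelian, then $|I_v|\le d_v/2-1$. If $v$ is quadratic, then $|I_v|\le d_v+1$. An Abelian stratum of dimension $d$ has $\int e^{-A}=\frac12(d-1)!\operatorname{Vol}\mathcal H$. By Theorem C and (1.1), we may therefore take
$$w_\Gamma=\frac{K^E}{(r-1)!}\prod_{z_j\in G,\,j\ne1}\kappa_j\ \prod_v(d_v-1)!\prod_{v\text{ Abelian}}2^{-d_v/2}.$$

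An Abelian component has at most $(Kd_v)^4$ choices of corner angles. Summing $\prod\kappa_j$ over the vertex labels of $G$ and over the quadratic corner angles costs at most $Kr^{2-q}$:

* If $q=0$, there are at most two labels, and $\sum\kappa_j\le2r$.
* If $q=2$, the angles are determined by the $d_v$ and $I_v$.
* If $q=1$ and $G$ has one vertex, at most one angle is free.
* If $q=1$ and $G$ has two vertices, the angles are determined. Indeed, if there are two quadratic corners, the dual graph is a cycle and all edges have equal length. Then $G$ has no loops, and the two corners lie at different vertices.

**The Abelian part.** Fix its total dimension $a$ and its set $I_0$ of singularities, and put $j=|I_0|$. Suppose it has $h$ components, with $n_v=|I_v|$. The product of the multinomial coefficients of $(n_v)$ and $(d_v-n_v)$ is at most that of $(d_v)$. Hence
$$j!\prod_v\frac{d_v!}{n_v!}\le a!\,\frac{\prod(d_v-n_v)!}{(a-j)!}\le\frac{a!}{h!}.$$
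There are at most $(a^h/h!)^2$ choices of $(d_v,n_v)$. So the Abelian factors, summed over shapes, angles, dimensions and partitions of $I_0$, total at most
$$K2^{-a/4}a!\sum_h\frac{(Ka^2)^h}{h!^3}\le K2^{-a/8}a!.$$

**Proof of (a) and (c).** A set can be split into two parts of sizes at most $b$ and $b'$ in at most $\binom{b+b'}b$ ways, as one sees by adding dummy elements. Put $r'=r-1-a$. Applying this to the even zeros outside $G$ shows that there are at most $\binom{r-1}a$ sets $I_0$.

The total weight with given $a$ is then at most $K2^{-a/8}$ times $r^2$ if $q=0$ (where $a=r-1$), and times $r/r'\leq a+2$ if $q=1$. If $q=2$, it is at most $K2^{-a/8}$ times
$$\sum_{d_1+d_2=r'}\ \sum_{I_1}\frac{(d_1-1)!(d_2-1)!}{r'!}\le\sum_{d_1+d_2=r'}\binom{r'+2}{d_1+1}\frac{(d_1-1)!(d_2-1)!}{r'!}\le K.$$
This proves (a), and also (c) for the terms with $a\ge\delta r/2$. The other terms in (c) have $q=2$ and $\min(d_1,d_2)\ge\delta r/2$. For these, count the sets $I_1$ by (E1).

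**Proof of (b).** Suppose the components other than the largest quadratic one contain $i$ poles and $j$ zeros of $\kappa$. By (E2), the total weight with given $D\le r/2$, $i$, $j$ and $q$ is at most
$$K^D(p/r)^i(D/r)^{D-i-j+q-1}.$$
If $q=1$, then $i=0$ and $j\le D/2-1$. If $q=2$, then $i+j\le D+1$ and $i+3j\le2D-1$.

So type I patterns, which require $p\ge i\ge1$, weigh at most $K^D((p+D)/r)^{\max(3,D/3)}$. Type II patterns weigh at most $K^D(D/r)^{\max(2,D/3)}$. Apply (E3). ∎

### 5.2. A priori bounds

Let $m$ be the number of even entries of $\kappa$, and put $r_0=r-m$, so that $r/2\le r_0\le r$. A transition in (5.1) lowers $r$ and $m$ by one and preserves $r_0$. It removes a pole with probability $p/(2(r-1))$. It creates one or two poles with probability at most $2/(r-1)$.

**Lemma 5.2.** *For all $\kappa$ with $m\ge1$,*
$$\mathcal R(\kappa)\le K\Big(\frac1{r^2}+\frac{p^3}{r^3}\Big)e^{Kp^3/r^2}.$$

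*Proof.* We improve a bound on $c$ in three steps. In each, the case $m=0$ is covered by Proposition 3.1.

**Step 1: an exponential bound.** The dimensions of the components of a pattern sum to $r-1$. So (5.1), Lemma 5.1(a) and induction give $c(\kappa)\le L_0^r$ for an absolute $L_0$.

Put $L=2L_0$, and fix $\delta\le1/8$ as in Lemma 5.1(b). Fix $\sigma\le\delta$ as in Lemma 5.1(c), small enough that $K_L\sigma^2\le1/4$. Choose $L_1\ge2$ with $L_1^\sigma\ge L_0$.

**Step 2: $c(\kappa)\le e^{o(r)}L_1^p$ uniformly.** Let $M(r)$ be the maximum of $1$ and of $c/L_1^p$ over tuples of dimension at most $r$. If $p\ge\sigma r$, then $c/L_1^p\le1$.

If $p<\sigma r$, use (5.1), bounding the smaller quadratic component by $L_0^D$ when $D\le\delta r$. This gives
$$\frac{c(\kappa)}{L_1^p}\le\Big(1-\frac p{4r}+K_L\frac{p^3}{r^3}+\frac Kr\Big)M(r-1)+Ke^{-\sigma r}\max_{r_1+r_2<r}M(r_1)M(r_2).$$
The bracket is at most $1+K/r$. The growth rate $\lambda=\limsup r^{-1}\log M(r)$ is finite by Step 1, and the inequality gives $\lambda\le\max(0,\lambda-\sigma)$. So $\lambda=0$.

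**Step 3: $c(\kappa)\le KW(\kappa)$, where $W=\exp(Bp^3/r_0^2)$.** Here $B=2\sigma_1^{-2}\log L_1$, and $\sigma_1\le\sigma$ is a small constant. If $p\ge\sigma_1r$, then $W\ge L_1^{2p}$, and the claim follows from Step 2.

Assume $p<\sigma_1r$, and let $M'(r)$ be the maximum of $c/W$ over dimensions at most $r$. We bound the three parts of (5.1).

*Patterns with $D>\delta r$.* If $\sigma_1$ is small, Step 2 and Lemma 5.1(c) bound their contribution by $Ke^{-\sigma r/2}$.

*Patterns with $D\le\delta r$.* Passing to the largest component lowers $r_0$ by at most $D+2$. In type I, this multiplies $W$ by at most $\exp(KB\sigma_1^3D)$, which is at most $2^D$ for small $\sigma_1$. In type II, there is a further bounded factor $K_B$. So these patterns contribute at most
$$M'(r-1)\,W(\kappa)\,\big(K_Lp^3/r^3+K_B/r^2\big).\tag{5.2}$$

*The transitions.* The expected value of $W$ after one transition, divided by $W(\kappa)$, is at most
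$$1-\frac p{2r}\big(1-e^{-Bp^2/r^2}\big)+K_B\frac{(p+1)^2}{r^3}\ \le\ 1-\frac{p^3}{4\sigma_1^2r^3}+K_B\frac{(p+1)^2}{r^3}.$$

Choose $\sigma_1$ so small that also $1/(4\sigma_1^2)\ge K_L+1$. Since $K_B(p+1)^2-p^3$ is bounded above, we obtain
$$M'(r)\le\max\big(K,\ (1+K/r^2)M'(r-1)+Ke^{-\sigma r/2}\big).$$
Hence $M'$ is bounded.

For $p<\sigma_1r$, the lemma follows from (5.2) and the bound for $D>\delta r$. For $p\ge\sigma_1r$, it follows from $\mathcal R\le c\le KW$. ∎

### 5.3. Conclusion

Run the Markov chain defined by (5.1), starting at $\kappa^{(0)}=\kappa$ and always removing the first even entry. After exactly $m$ steps it reaches a tuple $\kappa^{(m)}$ with only odd entries. The dimension stays at least $r/2$ throughout, and
$$c(\kappa)=\mathbb E\,c(\kappa^{(m)})+\sum_{t<m}\mathbb E\,\mathcal R(\kappa^{(t)}).$$

Let $Y$ be the number of steps that create a pole. There are at most $r/2$ steps, and each creates a pole with conditional probability $O(1/r)$. So $\mathbb E\,e^{\alpha Y}\le K_\alpha$ for every $\alpha>0$.

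The number of poles never exceeds $p+2Y$. Since $Y\le r/2$,
$$\frac{(p+2Y)^3}{r^2}\le\frac{4p^3+32Y^3}{r^2}\le\frac{4p^3}{r^2}+8Y.$$
Proposition 3.1 and Lemma 5.2 now give, for every stratum,
$$|c(\kappa)-1|\le K\Big(\frac1r+\frac{p^3}{r^2}\Big)e^{Kp^3/r^2}.$$
Since $r\ge g$, the exponential factor is bounded when $p\le g^{2/3}$. This proves Theorem A. ∎
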